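\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\C{\mathbb C}
\newcommand\DD{\mathbb D}
\newcommand\eps{\varepsilon}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}
\def\diam{\operatorname{diam}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\title[A sharp Carath\'eodory theorem]{A sharp Carath\'eodory theorem for~pseudoconvex domains in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every biholomorphism between bounded pseudoconvex domains in $\C^2$ with $\mathcal C^{1,\alpha}$-smooth boundaries extends to a bi-H\"older homeomorphism of the closures, provided that $\alpha>(\sqrt5-1)/2$. For $\alpha=(\sqrt5-1)/2$ even continuous extension can fail.
\end{abstract}

\maketitle

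\section{Introduction and motivation}

In 1913, C. Carath\'eodory proved that a conformal map between Jordan domains extends to a homeomorphism of their closures. The inequality of Gehring and Hayman \cite{GH} is a quantitative relative of this theorem: it controls the Euclidean size of hyperbolic geodesics, which are conformally invariant.

In several variables, one of the main reasons for studying the Euclidean behavior of the Kobayashi metric and its geodesics is to extend biholomorphisms to the boundary. Gehring-Hayman inequalities are known for strongly pseudoconvex domains \cite{KNT} and, in H\"older form, for finite type domains in $\C^2$ \cite{LPW}. The corresponding extension theorems assume finite type, Gromov hyperbolicity or visibility; see \cite{DF2, BGZ, BNT}, the recent preprint \cite{QI} and the survey \cite{PSS}. The other classical approach, due to Fefferman \cite{Fe} and Bell \cite{Be}, needs very smooth boundaries and regularity of the Bergman projection. On the negative side, there are counterexamples with piecewise smooth boundaries \cite{Fr}, and with smooth boundaries in non-Stein surfaces \cite{Ba}.

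We show that in $\C^2$ pseudoconvexity and a small amount of smoothness are enough, and we determine that amount.

\begin{theorem}\label{thm:main}
Let $D,D'\subset\C^2$ be bounded pseudoconvex domains with boundaries of class $\mathcal C^{1,\alpha}$ and $\mathcal C^{1,\alpha'}$, where $\alpha,\alpha'\in(0,1]$ and
$$\alpha(1+\alpha)\,\alpha'(1+\alpha')>1.$$
Then every biholomorphism $F:D\to D'$ extends to a bi-H\"older homeomorphism $\overline D\to\overline{D'}$.
\end{theorem}

This covers all $\mathcal C^2$-smooth pseudoconvex domains, including those whose boundaries contain analytic discs. For $\alpha=\alpha'$ the hypothesis says that $1+\alpha$ exceeds the golden ratio, and it cannot be weakened.

\begin{proposition}\label{prop:ex}
Let $\alpha=(\sqrt5-1)/2$. There is a bounded pseudoconvex domain in $\C^2$ with $\mathcal C^{1,\alpha}$-smooth boundary and a holomorphic involution of it which has no continuous extension to the closure.
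\end{proposition}

Part of the argument works in every dimension and for all exponents.

\begin{theorem}\label{thm:n}
Let $D,D'\subset\C^n$ be bounded pseudoconvex domains with $\mathcal C^{1,\alpha}$-smooth boundaries, $\alpha>0$. Every biholomorphism $D\to D'$ extends to a bi-H\"older homeomorphism of the closures in each of the following cases:
\begin{enumerate}
\item[(a)] one of the two boundaries contains no nonconstant analytic disc;
\item[(b)] the domains carry plurisubharmonic functions comparable to $-\operatorname{dist}(\cdot,\partial D)^{\eta}$ and $-\operatorname{dist}(\cdot,\partial D')^{\eta'}$, with $\eta+\eta'>1$.
\end{enumerate}
\end{theorem}

Case (b) applies as soon as one of the domains is convex. It follows that, for the domains in either theorem, visibility and the Gehring-Hayman inequality in the form $\diam\gamma_{z,w}\le C|z-w|^c$, for Kobayashi geodesics $\gamma_{z,w}$ and some $C,c>0$, are biholomorphic invariants.

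The proof compares the translations in the complex normal directions of $D$ and of $D'$. A Julia lemma shows that they almost commute. If $F$ is not H\"older, they then generate a copy of the Diederich-Forn\ae ss worm \cite{DF1}, on which an estimate of the Jacobian bounds the smoothness of the boundaries. Some tools have classical models. Our conormals imitate the dual maps of Lempert \cite{Le}, the harmonic rotation of the normal along a boundary disc goes back to \cite{BF}, and the weight $|z|^2$ is used in the spirit of \cite{Ko}. The involution is of the type used by Barrett \cite{Ba}.

We do not know whether Theorem~\ref{thm:main} holds for $n\ge3$, for proper maps, or without pseudoconvexity.

\section{Conormals of analytic discs and a Julia lemma}\label{sec:tools}

In this section the dimension is arbitrary. Let $G=F^{-1}$. Let $\delta$ be the signed distance to $\partial D$, positive in $D$, and let $\nu$ be a $\mathcal C^\alpha$ unit field extending the inner normal. Put $\beta=1/(1+\alpha)$. The same objects for $D'$ carry a prime, and we write $\delta'(z),\nu'(z)$ for their values at $F(z)$. Every statement has a symmetric version in which the two domains are exchanged.

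Near $\partial D$ we have
\begin{equation}\label{taylor}
\delta(z+w)=\delta(z)+\re\langle w,\nu(z)\rangle+O\big((\delta(z)+|w|)^{1+\alpha}\big),
\end{equation}
and hence, by the Cauchy estimates,
\begin{equation}\label{cauchy}
|F'(z)w|\lesssim |\langle w,\nu(z)\rangle|/\delta(z)+|w|/\delta(z)^\beta.
\end{equation}
So $\varrho_F=\delta\|F'\|$ and $\varrho_G=\delta'\|G'\|$ are bounded. By the Hardy-Littlewood lemma, our task is to bound them by a positive power of $\delta$.

Harrington \cite{Ha} proved that a bounded Lipschitz pseudoconvex domain carries a plurisubharmonic function $\lambda\simeq-\delta^\eta$ for some $\eta>0$. The Hopf lemma, applied to $\lambda\circ G$ and $\lambda'\circ F$, gives
\begin{equation}\label{hopf}
\log(1/\delta)\simeq\log(1/\delta')\quad\text{near }\partial D.
\end{equation}

\medskip

{\bf Orders of magnitude.} We argue with sequences and omit their index. A reference sequence $N\to\infty$ is given. A quantity is \emph{moderate} if its modulus is at most $e^{o(N)}$, \emph{appreciable} if its modulus is at least $e^{-o(N)}$, and \emph{negligible} if it is $O(e^{-cN})$ for some $c>0$. We write
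\begin{itemize}
\item $A\asymp B$ if $A/B$ is moderate and appreciable;
\item $A\approx B$ if $A/B-1$ is negligible;
\item $A\gtrapprox B$ if $A\ge(1-\eps)B$ with $\eps$ negligible.
\end{itemize}
The signs $\lesssim$ and $\simeq$ refer to constant factors. A point is \emph{deep} if $\log(1/\delta)\simeq N$. By \eqref{hopf}, $F$ preserves this notion.

We pass to subsequences freely. Thus a quantity which is not negligible may be assumed appreciable, and one which is $O(1/M)$ for every moderate $M$ is negligible. An estimate proved for every sequence of points of given sets is uniform on those sets.

If $g:\DD\to D$ is holomorphic and $g(0)$ is deep, then
\begin{equation}\label{harnack}
\Big|\log\frac{\delta(g(\zeta))}{\delta(g(0))}\Big|\lesssim\log\frac1{1-|\zeta|}+\log N.
\end{equation}
Indeed, $-\lambda\circ g$ is positive and superharmonic. By the Riesz representation, its mean on the circle of center $\zeta$ and radius $r=(1-|\zeta|)\delta(g(0))$ is $\lesssim\delta(g(0))^\eta(1-|\zeta|)^{-1}\log(1/r)$. On that circle $|g-g(\zeta)|\lesssim\delta(g(0))$. This gives one inequality, and exchanging the two points gives the other.

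\medskip

{\bf Conormals.} Let $\Omega$ be a product of compact convex planar sets of moderate diameter. A \emph{family} on $\Omega$ is a holomorphic map $g$ into $D$, with uniformly deep values, defined on a neighborhood of $\Omega$ of appreciable width. We may shrink the neighborhood at will.

\begin{lemma}\label{lem:con}
For every family $g$ there are holomorphic maps $\xi,X$ into $\C^n$ such that, with $k=|\xi|$,
$$\xi/k-\overline{\nu\circ g}\ \text{ is negligible},\qquad \xi\cdot X=1,\qquad k|X|\ \text{ is moderate}.$$
Subject to these conditions, $X$ can be prescribed at one point. The function $k$ is unique up to a constant factor and a factor $\approx1$. If $\Delta$ is a parameter disc with center $\zeta$ and appreciable radius $r$, then, along $\Delta$ and up to a negligible error,
\begin{equation}\label{grad}
r|\nabla\log k(\zeta)|\lesssim(\diam g(\Delta))^\alpha.
\end{equation}
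\end{lemma}

\begin{proof}
{\it Step 1: local construction.} We may assume that the domain of $g$ is a product of convex domains. Cover a smaller such product $U$ by moderately many Whitney polydiscs of that domain, so small that on the double of each $|\nu\circ g-\nu_0|<1/10$ for some unit vector $\nu_0$. Rescale one of them to unit size and put
$$\theta(\zeta,w)=\arg\langle w,\nu(g(\zeta))\rangle,\qquad |w-\nu_0|<1/10.$$

Consider an affine disc in the variables $(\zeta,w)$. Let $H$ be holomorphic on it, with $\im H=-\theta$ on the boundary and $\re H=0$ at the center. It is uniformly bounded because $\theta$ is H\"older. Let $t^2=\sup\delta\circ g$. The analytic disc $g+se^Hw$ has its boundary in $D$ if $0\le s\le t$, and also if $|s|=t$ and $\re s\ge Ct^{1+\alpha}$. By the continuity principle all these discs lie in $D$. Applying \eqref{taylor} to the two extreme values of $s$ gives $|\im H+\theta|\lesssim t^\alpha$ inside the disc.

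Thus $\theta$ has the mean value property on all affine discs, up to a negligible error. Mollify it at scale $e^{-cN}$ with $c$ small. This changes it negligibly, and by Taylor's formula the complex Hessian becomes negligible. Hence, on a smaller set, $\theta$ differs negligibly from $\im H_0$ for some holomorphic $H_0(\zeta,w)$. The function $H_0-\log\langle w,\nu(g(\zeta))\rangle$ is holomorphic in $w$ and has negligible imaginary part. So it is a real function of $\zeta$ alone, up to a negligible error, and $\partial_we^{H_0}(\zeta,\nu_0)$ is a local solution $\xi$.

For any local solution, $\arg(\xi\cdot\nu_0)$ and $\xi/(\xi\cdot\nu_0)$ are determined by $\nu\circ g$ up to negligible errors. The Cauchy estimates now give \eqref{grad} and the uniqueness of $k$.

{\it Step 2: gluing.} Multiply the local solutions by positive constants, continuing along segments from a base point. As $U$ is convex and there are moderately many polydiscs, the solutions then agree on overlaps up to negligible relative errors. A partition of unity gives a smooth $\xi^0$ with $\bar\partial\xi^0/|\xi^0|$ negligible.

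Let $\psi$ be the sum of the logarithms of the Poincar\'e densities of the factors of $U$. The functions $C\psi\pm\log|\xi^0|$ are plurisubharmonic for a large constant $C$. Moreover $e^{-\psi}$ is moderate, and it is appreciable at appreciable distance from $\partial U$. H\"ormander's estimate \cite{Ho} with the weight $3C\psi+2\log|\xi^0|$, followed by interior estimates, corrects $\xi^0$ to the required $\xi$.

{\it Step 3: the field.} Skoda's division theorem \cite{Sk} provides, for a constant $d$ depending on the dimensions and any plurisubharmonic $\varphi$, a solution of $\xi\cdot X=1$ with
$$\int|X|^2k^{-d}e^{-\varphi}\le2\int k^{-d-2}e^{-\varphi}.$$
With $\varphi=(d+2)(C\psi-\log|\xi^0|)$ we find that $k|X|$ is moderate. To add a vector $Y$ to $X(\zeta_0)$, where $\xi(\zeta_0)\cdot Y=0$, add to $X$ the field $(Y-(\xi\cdot Y)X)\langle X,X(\zeta_0)\rangle/|X(\zeta_0)|^2$.
\end{proof}

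\begin{definition}
We call $k$ the \emph{twist} of $g$ and $v=k\,\delta\circ g$ its \emph{height}. A \emph{normal field} is a holomorphic $X$ with $\xi\cdot X\approx1$ and $k|X|$ moderate. The same objects for $F\circ g$ are denoted by $\xi',k',v',X'$.
\end{definition}

By uniqueness, twists are compatible with restriction to subfamilies. By \eqref{harnack} and \eqref{grad}, each of $\delta,k,v$ changes by a moderate factor over a hyperbolic distance $o(N)$ in the parameter.

On a sector
$$S=\{y_1\le|y|\le y_2,\ |\arg y|\le\pi/(2\kappa)\},\qquad \log2\le\log(y_2/y_1)\lesssim N,$$
we use $\log y$ as the parameter. A family on $S$ is \emph{wide} if $\kappa\to1^+$.

\begin{lemma}\label{lem:min}
Let $g$ be a family.
\begin{enumerate}
\item[(a)] $\log v$ differs negligibly from a plurisuperharmonic function. If $v$ varies by a moderate factor, then $v$ is a plurisuperharmonic function times $1+o(1)$.
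\item[(b)] If $g$ is a family on $S$ and $v\ge\re y^\kappa$ for $|y|=y_2$, then $v\gtrapprox\re y^\kappa-y_1^\kappa$ on $S$.
\item[(c)] If $g$ is wide, then $|\log(v(y_2)/v(y_1))|\le\log(y_2/y_1)+o(N)$.
\item[(d)] There is a bounded function $B$ near $\partial D$ such that, for every one-parameter family, $B\circ g-\log k$ differs negligibly from a subharmonic function.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R(\zeta,a)$ be the distance from $a$ to the complement of the set $\{s\in\C:g(\zeta)+sX(\zeta)\in D\}$. By pseudoconvexity, $\log R$ is plurisuperharmonic. By \eqref{taylor}, $R\approx v+\re a$ whenever $a/v$ is moderate and $(v+\re a)/v$ is positive and appreciable.

(a) Take $a=0$ for the first assertion. For the second, use $a\log(R(\cdot,a)/a)$ with $a=N\sup v$.

(b) Put $f=y^\kappa-y_1^\kappa$ and $1/s=\max_S(\re f/v)$. Since $v\ge s\re f$ on the real axis, $M=\max_S s|y|^\kappa/v$ is moderate. For appreciable $\eps\in(0,1)$, apply the minimum principle to
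$$\log R\big(y,-(1-\eps)sf(y)\big)-\kappa\log|y|.$$
At a point where $v=s\re f$, this function is at most $\log(2\eps s)$. Hence, at some point of $\partial S$,
$$v-(1-\eps)s\re f\le4\eps s|y|^\kappa\le4\eps Mv.$$
There $\re f\le v$, so $s\ge1-4\eps M$. Since $\eps$ is arbitrary, $s\gtrapprox1$.

(c) Apply (b), after normalizing $v$, in the variables $y$ and $1/y$.

(d) Take a finite smooth partition of unity $\chi_i$ near $\partial D$ and unit vectors $e_i$ with $|\langle e_i,\nu\rangle|\ge1/2$ on the support of $\chi_i$. Put
$$B=C|z|^2-2\sum\chi_i\log|\langle e_i,\nu\rangle|,\qquad h_i=\log|\xi\cdot e_i|.$$
Up to a negligible error, $B\circ g-\log k=C|g|^2+\log|\xi|-2\sum\chi_i(g)h_i$. The $h_i$ are harmonic. Let $E$ be the largest $|\nabla(h_i-h_j)|$ among the indices which occur at a given point. The Laplacian of $\log|\xi|$ is $\gtrsim E^2$, and that of the sum is $O(E|g'|+|g'|^2)$. So a large $C$ works.
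\end{proof}

{\bf Rays.} A \emph{ray in $D$} from a deep point $p$ is a map
$$\gamma(y)=p+(y-\delta(p))X,\qquad |X|\text{ moderate},\quad\langle X,\nu(p)\rangle\approx1.$$
For every moderate $M$ and negligible $Y$, it is a family on
$$S_{M,Y}=\{\delta(p)/M\le|y|\le Y,\ |\arg y|\le\pi/2-1/M\},$$
with $k\approx1$ and $v\approx\re y$. We are interested in its other height $v'$. The ray is \emph{inverted} if $yv'(y)$ varies only by a moderate factor as $y$ runs over the negligible numbers $y\ge\delta(p)$. It is \emph{horizontal} if the same is true of $v'(y)$. By Lemma~\ref{lem:min}(c), the inverted rays are those on which $v'$ decays as fast as possible.

The \emph{profile} of the ray is
$$\phi(t)=\lim N^{-1}\log\big(1/\delta'(\gamma(e^{-tN}))\big),\qquad 0<t\le\lim N^{-1}\log(1/\delta(p)).$$
It is a Lipschitz function by \eqref{harnack}, and $\phi(t)\simeq t$ by \eqref{hopf}. So on an inverted or horizontal ray the limit of $N^{-1}\log k'$ is not constant. We will combine this with the following observation.

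\begin{lemma}\label{lem:bloch}
Suppose that $\lim N^{-1}\log k'(e^{-tN})$ has nonzero mean slope on an interval. Then $\varrho_F(\gamma(e^{-tN}))\ge c$ for a proportion at least $c$ of the $t$ in it. The constant $c>0$ depends only on the domains and on a lower bound for the modulus of the slope.
\end{lemma}

\begin{proof}
By \eqref{grad}, $F\circ\gamma$ has oscillation bounded below on the disc of center $y$ and radius $y/2$ for a positive proportion of the dyadic $y$. By Montel's theorem and the identity principle, $\int_y^{2y}|(F\circ\gamma)'|$ is then bounded below. Finally, by \eqref{cauchy}, $y|(F\circ\gamma)'(y)|$ differs negligibly from $\varrho_F$.
\end{proof}

The next lemma says that an inward step in $D'$ does not lower the height in $D$.

\begin{lemma}\label{lem:julia}
Let $\gamma$ be a ray in $D$ from $p$ which is not inverted, with $k'=1$ at $p$. Let $w\in\C^n$ satisfy one of the following conditions:
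\begin{enumerate}
\item[(i)] $|w|/\delta'(p)$ is moderate, and $\re\langle w,\nu'(p)\rangle/\delta'(p)$ is nonnegative or negligible;
\item[(ii)] $|w|\le m\delta'(p)/10$, where $m$ is appreciable and $v'\ge m\delta'(p)$ on every sector $S_{M,Y}$.
\end{enumerate}
Then the family $s\mapsto G(F(p)+sw)$, $s\in[0,1]$, satisfies $v(1)\gtrapprox v(0)$.
\end{lemma}

\begin{proof}
Use the variable $a=y/\delta(p)$, and renormalize the twists so that $v=v'=1$ at $a=1$. There are $c>0$ and a negligible $Y$ such that $A=Y/\delta(p)$ satisfies $Av'(A)\ge e^{cN}$. By Lemma~\ref{lem:min}(c) we may take $Y\ge e^{-cN/4}$.

Fix a large moderate $M$ and work on $S_{M,Y}$. There $v'\ge m/|a+1|$ for an appreciable $m$. In case (i) this follows from Lemma~\ref{lem:min}(c), and in case (ii) we use the given $m$. In both cases $b_0=\xi'(1)\cdot w$ is moderate and $\re b_0\ge-m/8$. Write $1/(b_0+m/4)=\mu+i\tau$, so that $\mu$ is positive and appreciable, and put
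$$b(a)=\frac1{\mu a+i\tau}-\frac m{2(a+1)}.$$
Then $b(1)=b_0$, $\re b\ge-v'/2$, and $(a+1)b(a)$ is moderate.

By Lemma~\ref{lem:con} there is a holomorphic field $L$ with $\xi'\cdot L=0$, $k'|L|$ moderate and $L(1)=w-b_0X'(1)$. Set
$$W=bX'+\frac2{a+1}L,\qquad g(a,s)=G\big(F(\gamma(a))+sW(a)\big).$$
By \eqref{taylor}, $g$ is a family for $s\in[0,1]$. Its restriction to $a=1$ is the family in the statement.

On the arc $|a|=A$ we have $|W|/\delta'(\gamma)\le e^{-cN+o(N)}$, so $|g-\gamma|\le e^{-cN/2}$. This is negligible compared with $\delta(\gamma)\gtrsim Y/M$. Together with \eqref{grad} in the variable $s$, it gives $v(a,1)\approx\re a$ on that arc. We now apply Lemma~\ref{lem:min}(b) to $g(\cdot,1)$, with $\kappa=1+O(1/M)$:
$$v(1,1)\gtrapprox A^{1-\kappa}(1-M^{-\kappa})\ge1-O(N/M).$$
Since $M$ is an arbitrary large moderate number, the lemma follows.
\end{proof}

Suppose that no ray in $D$ is inverted. Applying the lemma $O(N)$ times, we get
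\begin{equation}\label{mono}
v(y_2)\gtrapprox v(y_1)\quad\text{for } y_1\le y_2,\text{ along every ray in }D'.
\end{equation}
In particular, no ray in $D'$ is inverted either.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:n}}

We first show that a map which is not bi-H\"older has an inverted or a horizontal ray. The two cases are then excluded separately.

\subsection{Preparatory results: the normal translations commute}

In this subsection we assume that no ray is inverted. For a family $g$ put
$$T_ag=g+aX,\qquad T'_bg=G(F\circ g+bX').$$
These are families with one more parameter. Up to negligible relative errors, $T_a$ adds $\re a$ to $v$. If $a$ is imaginary, it preserves $v'$, by Lemma~\ref{lem:julia} applied in both directions. The same holds for $T'_b$ with the roles exchanged.

For a deep point $p$, normalize the twists by $v=v'=1$ at $p$, and let $\omega(p)$ be the norm of the vector
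$$\partial_a\partial_b\big(T'_bT_ap,\ F(T_aT'_bp)\big)\big|_{a=b=0}\in\C^{2n}.$$
It is moderate by the Cauchy estimates. The vector depends only negligibly on the normal fields used. For the field used second this follows from \eqref{cauchy}. Two choices $X_0,X_1$ of the field used first lie in the family $p+a(X_0+e^{cN}\tau(X_1-X_0))$, where $c$ is small and $|a|,|\tau|\le1/2$, and we apply the Cauchy estimate in $\tau$. We fix one choice at each point.

\begin{proposition}\label{prop:comm}
$\omega$ is negligible at deep points.
\end{proposition}

\begin{proof}
{\it Step 1.} Suppose that $\omega(p)$ is appreciable. We construct a disc $h$ of appreciable radius with $h(0)=p$, with $v,v'\gtrapprox1$ on it, and with $(h,F\circ h)'(0)$ appreciable.

The family $T'_{b_2}T_{a_2}T'_{b_1}T_{a_1}p$ is defined on a polydisc of appreciable radius $r$. Restrict it to
$$Q(a,b)=T'_{-b}T_{-a}T'_bT_ap.$$
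Then $v\approx1$ if $b$ is imaginary, and $v'\approx1$ if $a$ is imaginary. Also $v'\approx1$ if $b=0$. Indeed, $(Q(a,0)-p)/\delta(p)$ is moderate and has negligible normal component, so Lemma~\ref{lem:julia} applies in both directions.

Let $|b_*|\le r$. Over the half-disc $|a|\le r$, $\re a\ge0$, consider the curve
$$b=b_*\exp\big(-N^2(2a/r-a^2/r^2)\big).$$
On it $|b|\le r$, and $|b|\le e^{-N^2}$ over the semicircle. So $v'\approx1$ over the whole boundary of the half-disc, and $v'\gtrapprox1$ inside by Lemma~\ref{lem:min}(a). The other half-disc is treated likewise. Hence $v'\gtrapprox1$ for $|a|\le r/N^2$ and $|b|\le e^{-3}r$.

The derivative $\partial_a\partial_bQ(0)$ is a sum of four mixed derivatives. Those in $(a_1,b_1)$, $(a_1,b_2)$ and $(a_2,b_2)$ have the signs $+,-,+$, and each equals $\partial_a\partial_bT'_bT_ap$ up to a negligible error. The one in $(a_2,b_1)$ is negligible, since $T_{a_2}$ moves points negligibly. For $F\circ Q$ the first three are negligible and the fourth gives $-\partial_a\partial_bF(T_aT'_bp)$. Thus $\partial_a\partial_b(Q,F\circ Q)(0)$ is appreciable.

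It follows that $\partial_a(Q,F\circ Q)(0,b)$ is appreciable for some imaginary $b$ with $|b|\le e^{-3}r$. Prescribe the last normal field so that $Q(0,b)=p$. This changes $(Q,F\circ Q)$ negligibly, and we take $h=Q(\cdot,b)$.

{\it Step 2.} Suppose that $\omega(p_0)$ is appreciable. We may assume that $\delta(p_0)=e^{-N}$. Let $M$ be a moderate bound for $\omega$ on the layer $\{e^{-3N}\le\delta\le e^{-N/2}\}$, and define $\eps\to0$ by $\eps N=\log(M/\omega(p_0))+\sqrt N$. On the layer put
$$\Theta=\log\omega+|z|^2+|F|^2+\eps(\log\delta+B)+e^{\eta N}\lambda.$$
Choose $p$ with $\Theta(p)\ge\sup\Theta-e^{-N}$. Comparison with $\Theta(p_0)$ shows that $\omega(p)$ is appreciable and that $e^{-2N}\le\delta(p)\le N^Ce^{-N}$.

Let $h$ be the disc of Step 1 at $p$. By \eqref{harnack} it stays in the layer. Forming $T'_bT_ah$ and $T_aT'_bh$, we see that $\omega\circ h$ differs negligibly from $vv'|Z|$, where $Z$ is holomorphic and moderate. Take a circle of appreciable radius $\rho$ on which $|Z|\ge|Z(0)|/2$.

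On this circle the means of $\log\omega$, of $\log\delta+B=\log v+B-\log k$ and of $e^{\eta N}\lambda$ are at least their values at $p$, up to negligible errors. Here we use $v,v'\gtrapprox1$ and Lemma~\ref{lem:min}(d). The mean of $|z|^2+|F|^2$ exceeds its value at $p$ by at least $\rho^2|(h,F\circ h)'(0)|^2$, which is appreciable. This contradicts the choice of $p$.
\end{proof}

\begin{proposition}\label{prop:hor}
If $\varrho_F(p)$ is appreciable at a deep point $p$, then every ray in $D'$ from $F(p)$ is horizontal, and $\varrho_F$ is appreciable along it.
\end{proposition}

\begin{proof}
Regard the ray as a family in $D$, with $v=1$ at $p$ and with normal field $X$. Put $V=F'X$. By \eqref{cauchy}, $v|V|$ differs negligibly from $\varrho_F$. By Proposition~\ref{prop:comm}, $yv\,\partial_yV$ is negligible, and $v\gtrapprox1$ by \eqref{mono}. Integration shows that $V$ varies negligibly. So $|V|$ is appreciable throughout. Since $\varrho_F$ is bounded, $v$ is moderate.
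\end{proof}

\subsection{Proof of Theorem~\ref{thm:n}}

Put $P=1/\eta-1$. Every wide family $g$ satisfies
\begin{equation}\label{wind}
k(y_1)/k(y_2)\le(y_2/y_1)^Pe^{o(N)}.
\end{equation}
It suffices to check this when $y_2/y_1\le e^{cN}$ with $c$ small, and $k(y_1)=1$. With $s=\delta(g(y_1))^{1/2}$, the map $h=g+s(y/y_1)X$ is a wide family and $\delta\circ h\approx s\re(y/y_1)/k$. Comparison with $\re y^\kappa-y_1^\kappa$ shows that the positive superharmonic function $-\lambda\circ h$ grows by at most the factor $(y_2/y_1)e^{o(N)}$. This is \eqref{wind}.

Define $P'$ in the same way. In case (b) we have $PP'<1$. In case (a), say with no discs in $\partial D'$, we may take $P'=0$ by Montel's theorem and \eqref{grad}. So we may assume that $PP'<1$ and $P'<1$. On an inverted ray in $D$, the distance $\delta'=v'/k'$ would then grow by at most a moderate factor, contradicting \eqref{hopf}. Hence no ray is inverted.

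If the theorem fails, we may assume by symmetry that $\varrho_F$ is appreciable at a deep point. Proposition~\ref{prop:hor} and Lemma~\ref{lem:bloch} give a deep point where both $\varrho_F$ and $\varrho_G$ are appreciable. The rays from it in both domains are horizontal. Following them and using \eqref{wind} and \eqref{hopf}, we find that at this point
$$\log(1/\delta)\le P\log(1/\delta')+o(N),\qquad\log(1/\delta')\le P'\log(1/\delta)+o(N).$$
This contradicts $PP'<1$.\qed

\subsection{Theorem~\ref{thm:main} -- inverted case}

From now on $n=2$. Let $u=\det F'$. For $2\times2$ matrices we have $\|F'\|=|u|\,\|G'\|$, that is,
\begin{equation}\label{jac}
|u|=\frac{\delta'\varrho_F}{\delta\varrho_G}.
\end{equation}
Also $|u|^2=K_D/K_{D'}$, the quotient of the Bergman kernels on the diagonal. The Ohsawa-Takegoshi theorem \cite{OT}, applied to a complex normal line, gives $K_D\gtrsim\delta^{-2}$. An inscribed bidisc gives $K_{D'}\lesssim\delta'^{\,-2-2\beta'}$. Hence
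\begin{equation}\label{jaclow}
|u|\gtrsim\delta'^{\,1+\beta'}/\delta.
\end{equation}
The last special feature of dimension two is that a large disc and the normal direction form a coordinate system.

\begin{lemma}\label{lem:chart}
Let $f$ be a family on $\overline\DD$ in $D'$, with $\ell=|f'(0)|$ appreciable, and let $\eps=\max\delta'\circ f$. Every holomorphic $h:\DD\to D'$ with $h(0)=f(0)$ can be written, for $|\tau|\le c\ell^2$, as
$$h(\tau)=f(\zeta(\tau))+s(\tau)\nu_0,\qquad|\zeta|\lesssim|\tau|/\ell,\quad|s|\lesssim\eps|\tau|/\ell^2,$$
where $\nu_0$ is the normal at $f(0)$.
\end{lemma}

\begin{proof}
By \eqref{taylor}, $\langle f'(0),\nu_0\rangle$ is negligible. So the projection of $f$ along $\nu_0$ is univalent on a disc of radius $\simeq\ell$ and covers a disc of radius $\simeq\ell^2$. This defines the holomorphic functions $\zeta$ and $s$. The function $s$ vanishes at $0$ and omits the segment $[-c,-2\eps]$. Its bound follows by subordination to the Koebe function.
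\end{proof}

\begin{proposition}\label{prop:inv}
No ray is inverted.
\end{proposition}

\begin{proof}
Suppose that a ray $\gamma$ in $D$ is inverted. By Lemma~\ref{lem:bloch} it contains a point with $\varrho_F\gtrsim1$. The normal ray in $D'$ from this point is inverted too. Otherwise, by Lemma~\ref{lem:julia}, $v'$ would not decrease along $\gamma$ over any moderate range above the point.

Thus there exists what we call a \emph{pencil}. It consists of a family $f$ on $\overline\DD$ in $D'$, with $k'(0)=1$, which converges to a map $f_\infty$ with $f_\infty'(0)\ne0$; of a map
$$\Psi(\zeta,b)=G(f(\zeta)+bX'(\zeta)),\qquad\re b>0,$$
whose central ray $\zeta=0$ is inverted; and of an interval $I=[e^{-t_1N},e^{-t_2N}]$, $0<t_2<t_1$, such that $e^{t_1N}\delta'\circ f$ is negligible. Averages and proportions on $I$ refer to $dy/y$. Let $\bar v(y)$ be the mean of $v$ over $\{|\zeta|<1/2,\ |b-y|<y/2\}$.

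\medskip

{\it Step 1. Outside a proportion $o(1)$ of the $y\in I$, the function $v(\zeta,yb)/\bar v(y)$ tends to $\re(1/b)$ in $L^1_{\rm loc}(\{|\zeta|<1/2,\ \re b>0\})$.}

By Lemma~\ref{lem:min}(a), these functions cluster in a compact set of positive plurisuperharmonic functions $w$ with $\bar w(1)=1$. Let $\mathbb P$ be a weak limit of their distributions as $y$ runs over $I$. It is invariant under dilation of $b$ followed by normalization. Since $y\bar v(y)$ varies by a moderate factor, telescoping gives $\int\log(r\bar w(r))\,d\mathbb P=0$ for each $r>0$.

Let $W(b)$ be the mean of $w(\cdot,b)$ over $|\zeta|<1/2$, and put
$$E(r)=r\int_{-\pi/2}^{\pi/2}W(re^{i\theta})\cos\theta\,d\theta.$$
By the Riesz-Herglotz representation in the half-plane, $E$ is nondecreasing, $E(r)\simeq r\bar w(r)$, and $E$ is constant only if $W=\re(1/b)$. By invariance, the mean of $\log(E(r)/(r\bar w(r)))$ does not depend on $r$. Hence $\log(E(r)/E(1))$ has mean zero, and $E$ is almost surely constant.

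Since $\re(1/b)$ is a minimal harmonic function, $w=c(\zeta)\re(1/b)$. A plurisuperharmonic function which is harmonic in $b$ has $\partial_\zeta\bar\partial_bw=0$. So $c=1$.

\medskip

With $X$ a normal field of $\Psi$, let $m(\zeta)$ be the limit of the averages over $I$ of
$$\bar v(y)\,|(F'X)(\zeta,y)|.$$
Since $\bar v\lesssim v$, these are norms of holomorphic maps of $\zeta$ which are bounded, for $|\zeta|\le1/2$, by a constant depending only on the domains. Thus $m$ is continuous and $\log m$ is subharmonic. The \emph{value} of the pencil is $\log m(0)+|f_\infty(0)|^2$.

\medskip

{\it Step 2. Some pencil has $m(0)>0$.}

Take the pencil found above. The map $f(\zeta)+s\nu_0$ embeds the bidisc $\{|\zeta|<c,\ |s-y|<y/2\}$ in $D'$ with Jacobian bounded below. So $K_{D'}\lesssim\delta'^{\,-2}$ for $(\zeta,b/y)$ near $(0,1)$. There $|u|\gtrsim\delta'/\delta$, and $\varrho_F\gtrsim\varrho_G$ by \eqref{jac}.

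By Lemma~\ref{lem:bloch} we can choose $I$ so that $\varrho_G\gtrsim1$ at $(0,y)$ for a positive proportion of the $y\in I$. By the Cauchy estimates for $y\partial_b\Psi$, this persists for $(\zeta,b/y)$ in a fixed neighborhood of $(0,1)$. On that neighborhood $v|F'X|\gtrsim1$. Step 1 and equicontinuity allow us to replace $v$ by $\bar v$.

\medskip

{\it Step 3. From a pencil with $m_0=m(0)>0$ we get one whose value is larger by at least $cm_0^2$, where $c$ depends only on the domains.}

Let $y_1$ be the first point of $I$ where $\bar v|F'X|\ge m_0/2$ on the central ray. The part of $I$ above $y_1$ has logarithmic length $\gtrsim N$, and the average over it is at least $m_0-o(1)$. At $p=\Psi(0,y_1)$ we have $\varrho_F\ge m_0/3$. So
$$f_1(\zeta)=F\big(p+\zeta\delta(p)\nu(p)/2\big)$$
has $|f_1'(0)|\ge m_0/7$. Build a pencil $\Psi_1$ on $f_1$ with the same central ray and the same twist along it. Its interval is the part of $I$ above $y_1$, less an arbitrarily small initial proportion.

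Apply Lemma~\ref{lem:chart} to the disc $F\circ\Psi(\cdot,y)$. Note that $X'$ is a multiple of $\nu_0$ of size $\simeq1$ plus a moderate multiple of $f'$. It follows that, for small $r$, the points $\Psi_1(\zeta,b)$ with $|\zeta|+|b/y-1|\le r$ are of the form $\Psi(\tilde\zeta,\tilde b)$ with $|\tilde\zeta|+|\tilde b/y-1|=O(r)$. For most $y$ we have $v\ge(1-O(r)-o(1))\bar v(y)$ at these points, by Step 1 and the Hartogs lemma. Step 1 for $\Psi_1$ now gives $\bar v_1\ge(1-o(1))\bar v$ for most $y$. Thus passing to $\Psi_1$ lowers the value by as little as we wish.

By subharmonicity, $\log m_1+|f_{1,\infty}|^2$ exceeds its value at $0$ by at least $|f_{1,\infty}'(0)|^2/16$ at some point of the circle $|\zeta|=1/4$. Move this point slightly so that $f_{1,\infty}'$ does not vanish there, and restrict $f_1$ to a small disc around it. The new central ray is inverted by \eqref{harnack} and \eqref{grad}. By Step 1, the value of the new pencil is that of $\log m_1+|f_{1,\infty}|^2$ at the chosen point.

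\medskip

The values of all pencils are bounded above. By Step 2 their supremum is finite, and Step 3 applied near the supremum gives a contradiction.
\end{proof}

\subsection{Theorem~\ref{thm:main} -- horizontal case}

The exact smoothness of the boundaries enters only here.

\begin{proposition}\label{prop:slope}
Suppose that the profile of a horizontal ray $\gamma$ in $D'$ has derivative $q>0$ at an interior point $t_*$. Then $q\le\beta'/\alpha$, and there is a horizontal ray in $D$ whose profile is $t/q+o(t)$ as $t\to0$.
\end{proposition}

By Lemma~\ref{lem:bloch} there are $y_*=e^{-t_*N+o(N)}$ with $\varrho_G\gtrsim1$ at $\gamma(y_*)$. Consider the wide family $g(b)=G(\gamma(y_*b))$, normalized by $k(1)=v'(1)=1$, and put
$$\Phi(a,b)=g(b)+aX(b).$$
We write $|a|=e^{-tN}$ and $|b|=e^{\sigma N}$, with $t>0$ and $\sigma\ge0$ small. As $\gamma$ is horizontal,
$$k(b)\asymp e^{-\chi(\sigma)N},\qquad\chi(\sigma)=q\sigma+o(\sigma).$$
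Let $\sigma_t=t/q+o(t)$ be the first root of $\chi(\sigma)=t$. For $\sigma<\sigma_t$, \eqref{taylor} gives
\begin{equation}\label{flat}
k(b)\,\delta(\Phi(a,b))=\re a+|a|\,O\big(e^{-cN}+e^{-\alpha(t-\chi(\sigma))N+o(N)}\big),
\end{equation}
where $c>0$ does not depend on $t$ or $\sigma$.

After rescaling $a$, the curves $\Phi(\cdot,b)$ are rays in $D$. By Proposition~\ref{prop:hor}, the ray $\Phi(\cdot,1)$ is horizontal and $\varrho_G$ is appreciable along it. Let $\phi$ be its profile. In the first two claims $a$ is positive and $\sigma<\sigma_t$.

\bigskip

{\bf Claim 1.} $v'(a,b)\asymp|b|$ for $|\arg b|\le\pi/4$.

\begin{proof}
The lower bound is \eqref{mono} along $\Phi(\cdot,b)$, because $v'(0,b)\approx\re b$. The upper bound follows from $v'(a,1)\asymp1$ and Lemma~\ref{lem:min}(c) in the variable $b$.
\end{proof}

{\bf Claim 2.} $\phi(t)=\sigma_t$.

\begin{proof}
We first show that $b\,\partial_b(F\circ\Phi)$ is negligible for $|\arg b|\le\pi/8$. Suppose it is appreciable at $(a_0,b_0)$, and let
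$$f(\zeta)=F\big(\Phi(a_0,b_0(1+\zeta/10))\big).$$
On this disc $v\approx a_0$ by \eqref{flat}. On the ray $\Phi(\cdot,b)$ through any of its points, every point of a sector $S_{M,Y}$ is reached from $g(b)$ by $O(N)$ inward steps as in Lemma~\ref{lem:julia}(i). So $v'\gtrapprox\re b$ on these sectors. By Claim 1, hypothesis (ii) of that lemma holds for an appreciable $m$. Therefore $v\gtrapprox a_0$ at all the points $G(f(\zeta)+s\nu_0)$ with $|s|\le m\delta'(f(\zeta))/10$.

By Lemma~\ref{lem:chart}, these points include $\Phi(a_0(1+\tau/2),b_0)$ for $\tau$ in a disc of appreciable radius. But there $v\approx a_0(1+\re\tau/2)$, a contradiction.

Now \eqref{grad} gives $k'(a,b)\approx k'(a,1)$ for real $b$. By Claim 1 and \eqref{flat},
$$\delta'(\Phi)\asymp e^{-(\phi(t)-\sigma)N},\qquad\delta(\Phi)\asymp e^{-(t-\chi(\sigma))N}.$$
Let $\sigma\to\sigma_t$ and use \eqref{hopf}.
\end{proof}

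{\bf Claim 3.} $\alpha q\le\beta'$.

\begin{proof}
Otherwise choose $\rho_0$ with $\beta'<\rho_0<\min(\alpha q,1)$, and put $\rho=\rho_0\phi(t)$. By Claim 2 we can fix $t$ so small that $\rho<c$ and
$$\rho-\sigma<\alpha(t-\chi(\sigma))\quad\text{for }0\le\sigma\le\rho.$$
Put $A=e^{-tN}$, $Y=e^{-\rho N}$ and $p=\Phi(A,1)$.

Let $x$ be real with $|x|\le NA$. By \eqref{flat}, the points $\Phi(ix+Ah,b)$ with $Y\le h\le1$ and $1\le b\le h/Y$ are deep points of $D$. Since the inequalities above are strict, this triangle is covered by finitely many rectangles on which the map is a family, and their twists fit together by uniqueness. Also by \eqref{flat}, the diagonal
$$b\mapsto\Phi(ix+AYb,b),\qquad1\le|b|\le1/Y,$$
is a wide family. At its upper end $v'\asymp1/Y$ by Claim 1. By Lemma~\ref{lem:min}(c), $v'(ix+AY,1)$ is appreciable.

Next we estimate the twist on $b=1$. Let $d_j(x)$ be the diameter of the image under $F\circ\Phi(\cdot,1)$ of the disc with center $ix+2^jAY$ and radius $2^{j-1}AY$, where $1\le2^j\le2/Y$. By \eqref{grad}, for every $\eps>0$,
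$$\Big|\log\frac{k'(ix+AY,1)}{k'(A,1)}\Big|\le\eps N+C_\eps\sum_jd_j(x)^2+o(N).$$
The map $F\circ\Phi(\cdot,1)$ is bounded and holomorphic for $\re a>AY/10$, $|a|<10NA$. By the Littlewood-Paley inequality, the last sum has bounded mean on every interval of length $A$. Hence the left side has mean $o(N)$ with respect to $A\,dx/(A^2+x^2)$.

Finally, represent the harmonic function $\log|u\circ\Phi(\cdot,1)|$ at $a=A$ by its boundary values on the half-disc $\{\re a\ge AY,\ |a-AY|\le NA\}$. The function is $O(N)$, and the semicircle has harmonic measure $O(1/N)$. On the diameter $\delta\approx AY$, and we have just shown that the mean of $\log\delta'$ there is at least $\log\delta'(p)-o(N)$. So \eqref{jaclow} gives
$$\log|u(p)|\ge(1+\beta')\log\delta'(p)-\log(AY)-o(N).$$
Since $\varrho_G(p)$ is appreciable, \eqref{jac} gives
$$\log|u(p)|\le\log\delta'(p)-\log A+o(N).$$
Thus $\rho\le\beta'\phi(t)$, contrary to the choice of $\rho_0$.
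\end{proof}

Claims 2 and 3 prove Proposition~\ref{prop:slope}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:inv} no ray is inverted. If the theorem fails, we may assume by symmetry that $\varrho_F$ is appreciable at a deep point. Proposition~\ref{prop:hor} gives a horizontal ray in $D'$. Its profile is Lipschitz and comparable to $t$, so it has a derivative $q>0$ somewhere.

By Proposition~\ref{prop:slope}, $q\le\beta'/\alpha$, and there is a horizontal ray in $D$ whose profile has derivatives larger than $1/q-\eps$ for every $\eps>0$. The same proposition, with the domains exchanged, gives $1/q\le\beta/\alpha'$. Hence $\alpha\alpha'\le\beta\beta'$, which contradicts the hypothesis.
\end{proof}

\section{Proof of Proposition~\ref{prop:ex}}

Let $\alpha=(\sqrt5-1)/2$ and $m=1+\alpha=1/\alpha$. Choose a smooth decreasing involution $\varphi$ of $\mathbb R$ with $\varphi''>0$ such that
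$$\varphi(s)=|s|^m\ \text{ for }s\ll0,\qquad\varphi(s)=-s^\alpha\ \text{ for }s\gg0.$$
Its graph is obtained by joining these two arcs, which are mirror images in the diagonal, by a symmetric arc of positive curvature. For $s\in\mathbb R$ and $w\in\C$ put
$$P(s,w)=|w|^{1+m}\varphi(s|w|^{-m}),$$
extended by continuity to $w=0$. Near a point $(s,0)$ it equals $|s|^m$ if $s<0$, and $-s^\alpha|w|^m$ if $s>0$. So it is $\mathcal C^{1,\alpha}$ away from the origin.

Moreover $P(rs,r^\alpha w)=r^mP(s,w)$. Hence on the shell $|s|+|w|^m\simeq r\le1$ the gradient of $P$ is $O(r^\alpha)$ and has bounded $\mathcal C^\alpha$ seminorm. Points of this shell are at distance $\gtrsim r$ from the much smaller shells. Thus $P$ is $\mathcal C^{1,\alpha}$ near the origin too.

With $x=\log|z|$ and a small $t_0>0$, let
$$D_0=\{(z,w):|x|<\pi,\ |w|<t_0,\ P(\cos x,w)<\re(we^{-ix})\}.$$
Its closure meets $\{w=0\}$ in the annulus $|x|\le\pi/2$, where $\nabla P=0$. So $\partial D_0$ is $\mathcal C^{1,\alpha}$-smooth near this annulus.

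On $D_0$ we have $w\ne0$, and $x'=\arg(we^{-ix})$ can be chosen in $(-2,2)$. This defines a holomorphic branch of $\log w$ with imaginary part $x+x'$. In the local coordinates $\zeta_1=\log w-i\log z$ and $\zeta_2=i\log z$ we have $\im\zeta_1=x'$ and $\im\zeta_2=x$. The defining inequality becomes
$$r\varphi(\cos x/r)-\cos x'<0,\qquad r=|w|^m=e^{m\re(\zeta_1+\zeta_2)}.$$
Since $\varphi$ is a decreasing involution, this condition is symmetric in $\zeta_1$ and $\zeta_2$. Their exchange is the involution
$$F(z,w)=(w^{-i}/z,\ w)$$
of $D_0$.

We check that this hypersurface is strongly pseudoconvex for $0<|w|<t_0$. Where $\cos x/r\ll0$, the inequality reads
$$\re e^{\zeta_1}>e^{-\re\zeta_2}|\cos x|^m.$$
The Laplacian of the right side is
$$(m-1)e^{-\re\zeta_2}|\cos x|^{m-2}(m\sin^2x-\cos^2x),$$
which is positive because $|\cos x|\le t_0^\alpha$. The part where $\cos x/r\gg0$ follows by symmetry. On the remaining part $\cos x/r$ is bounded. There the second $x$-derivative of the defining function is $\simeq1/r$, all its other first and second derivatives are bounded, and its $\zeta_1$-derivative has modulus $\simeq1$. So the Levi form is positive if $t_0$ is small.

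Now intersect $D_0$ with $\{\log|w|+x^2+x'^2<\log t_0-1\}$. The two strongly pseudoconvex hypersurfaces meet transversally, away from $w=0$. Round off the corner by a regularized maximum of $F$-invariant strictly plurisubharmonic defining functions. The component containing the points $(1,t)$, for small $t>0$, is a bounded pseudoconvex domain with $\mathcal C^{1,\alpha}$-smooth boundary, and $F$ preserves it. But $F(1,t)=(t^{-i},t)$ has no limit as $t\to0^+$.\qed

\end{document}
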